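\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation and Remarks}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}
\newcommand\fm{\mathfrak m}
\newcommand\tC{\widetilde C}
\newcommand\reg{\operatorname{reg}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\gr{\operatorname{gr}}

\begin{document}

\title[Double point classes of singular varieties]{On the Eisenbud--Goto bound for structure sheaves: Double point classes of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eisenbud--Goto conjecture predicts that the structure sheaf of a non-degenerate projective variety $X$ of degree $d$ and codimension $e$ is $(d-e)$-regular. This is known for smooth varieties and for isolated $\mathbb Q$-Gorenstein singularities, and it is false in general. We prove it for all varieties with Kawamata log terminal singularities, with no restriction on the dimension of $X$ or of its singular locus. In particular, the full conjecture holds for projectively normal varieties with such singularities.

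The main step is to show that the double point class $(d-\dim X-2)H-K_X$ is nef on every Cohen--Macaulay $\mathbb Q$-Gorenstein variety, normal or not. We also prove a sharper version for inner projections.

Finally, we show that some condition on the singularities is needed even for projections of smooth rational normal scrolls. Their regularity can be doubly exponential in a power of $d-e$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are irreducible, reduced and defined over $\CC$.

Let $X\subset\PP^r$ be a non-degenerate projective variety of dimension $n$, degree $d$ and codimension $e$, with hyperplane class $H$. The study of varieties of low degree is guided by the idea that the number $d-e$ controls the cohomology of $X$. If $d-e=1$, this follows from the classification of Del Pezzo and Bertini. If $d-e=2$, then $X$ is a normal Del Pezzo variety or a projection of a variety of minimal degree from a point \cite{Fu,BS}. In the second case the secant locus of that point governs the cohomology of $X$ \cite{BS}, and Brodmann and Park \cite{BP} determined all secant loci which occur.

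For arbitrary $d-e$, the same idea is expressed by the conjecture of Eisenbud and Goto \cite{EG} that $\reg(X)\le d-e+1$. This inequality has two parts: $X$ is $(d-e)$-normal, and
\begin{equation}\label{EG}
H^i(X,\OO_X(k))=0\quad\text{for all } i>0 \text{ and } k\ge d-e-i .
\end{equation}
The second part says that $\reg(\OO_X)\le d-e$. McCullough and Peeva \cite{MP} disproved the conjecture, and their examples violate \eqref{EG}; see also \cite{Ch}. This leads to the following problem.
\begin{equation}\label{problem}
\text{For which singularities does the bound \eqref{EG} hold?}
\end{equation}

For smooth $X$, the bound is due to Noma \cite{No} and Kwak--Park \cite{KP}. Moraga, Park and Song \cite{MPS} extended it to normal varieties with isolated $\mathbb Q$-Gorenstein singularities. By passing to hyperplane sections, it also follows from \cite{GLP} for all surfaces and from \cite{Ni} for threefolds with rational singularities. Our main result, Theorem \ref{main}, treats Kawamata log terminal (klt) singularities in all dimensions:
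\begin{equation}\label{intro-main}
\text{\emph{If $X$ is klt, then $\reg(\OO_X)\le d-e$.}}
\end{equation}
This includes all canonical and all quotient singularities. The bound is attained by hypersurfaces and by varieties of minimal degree. As a consequence, the Eisenbud--Goto conjecture holds for projectively normal klt varieties (Corollary \ref{projnormal}). We do not prove $(d-e)$-normality in general, which is open even for smooth varieties.

The proofs in \cite{No,KP,MPS} use secant loci with respect to a linear centre. If a smooth $X$ is projected onto a hypersurface, the secant locus is a divisor of class $(d-n-2)H-K_X$. By moving the centre, Mumford showed that this class is base point free \cite{BM}; see also \cite{Il}. Noma treated the class $(d-r-1)H-K_X$, which arises from inner projections; see also \cite{CP}. However, a point of embedding dimension greater than $n+1$ lies on the secant locus of \emph{every} centre. Moving the centre therefore says nothing about curves which consist of such points.

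We overcome this in Section 3. We project $X$ onto $\PP^n$ and pass to the Galois closure. There we consider simultaneously all the sheets which come together along a given curve. A Gram determinant of the trace form on these sheets defines an effective divisor which does not contain the curve. In Section 4 we deduce:
\begin{equation}\label{intro-nef}
\begin{gathered}
\text{\emph{If $X$ is Cohen--Macaulay and $\mathbb Q$-Gorenstein,}}\\
\text{\emph{then $(d-n-2)H-K_X$ is nef.}}
\end{gathered}
\end{equation}
This is Theorem \ref{outer}. Its counterpart for inner projections is Theorem \ref{inner}. It applies to all curves except those which consist, up to finitely many points, of non-birational centres of projection. In Section 5 we study these curves and prove \eqref{intro-main}.

In Section 6 we return to the setting of \cite{BP}, with centres of higher dimension. Theorem \ref{scroll} shows that projections of smooth rational normal scrolls can have regularity essentially as large as that of an arbitrary ideal generated by quadrics.

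\section{Preliminaries}

\begin{notation}\label{admissible}
(A) We call a projective variety $Z$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $Z$ satisfies $S_2$ and is Gorenstein in codimension one;
\item[(ii)] the reflexive power $\omega_Z^{[m]}$ is invertible for some $m\ge1$;
\item[(iii)] $Z$ is Cohen--Macaulay outside a finite set.
\end{enumerate}
Then $K_Z$ denotes the $\mathbb Q$-Cartier class $\frac1m c_1(\omega_Z^{[m]})$.

(B) We keep the meaning of $X,n,d,e,r$ and $H$, and assume $n\ge2$. We write $T_xX\subseteq\PP^r$ for the embedded Zariski tangent space. A point $x\in X$ is a \emph{birational centre} if the projection from $x$ maps $X$ birationally onto its image. If $e\ge2$, a general point of $X$ is a birational centre, by the trisecant lemma.
\end{notation}

\begin{notation}\label{klt}
Let $X$ be klt. We use the following standard facts; see \cite[Chapters 2 and 5]{KM}.

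(A) $X$ has rational singularities. Hence it is Cohen--Macaulay and admissible. Its general hyperplane sections are klt.

(B) If $kH-K_X$ is ample, then $H^i(X,\OO_X(k))=0$ for $i>0$. Moreover, $H^i(X,\OO_X(-k))=0$ for $i<n$ and $k>0$.

(C) Let $f:X'\to X$ be a generically finite surjective morphism of projective varieties. Then $H^i(X,\OO_X(k))\to H^i(X',f^*\OO_X(k))$ is injective. To see this, pass to resolutions and use the trace map.
\end{notation}

\begin{notation}\label{duality}
Let $Z$ be admissible of dimension $n$, and let $\pi:Z\to\PP^n$ be a generically finite surjective morphism. Put
\[
L=\pi^*\OO(1),\qquad \cN=\omega_Z\otimes L^{n+1},\qquad N=K_Z+(n+1)L .
\]
Over the open set where $\pi$ is finite, duality gives $\pi_*\cN=\mathcal Hom(\pi_*\OO_Z,\OO_{\PP^n})$. This open set contains all points of codimension one. By means of the trace form we regard $\cN$ as a subsheaf of the function field $\CC(Z)$. Over that open set it is then Dedekind's complementary module
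\[
\{\theta\in\CC(Z)\mid \operatorname{Tr}(\theta\,\pi_*\OO_Z)\subseteq\OO_{\PP^n}\}.
\]
Write $\cN^{[m]}=\OO_Z(mR)$. The $\mathbb Q$-Cartier divisor $R$ has class $N$. If $Z$ is normal and $\pi$ is finite, then $R$ is the ramification divisor.
\end{notation}

\section{The Canonical Degree of a Curve}

We keep Notation and Remarks \ref{duality}, and we assume throughout this section that
\begin{equation}\label{contracted}
K_Z\cdot V\ge0\quad\text{for every curve $V\subset Z$ contracted by $\pi$.}
\end{equation}

\begin{notation}\label{sheets}
(A) Let $\delta=\deg\pi$. The $\delta$ embeddings of $\CC(Z)$ into its Galois closure over $\CC(\PP^n)$ define a point of $Z^\delta$. Let $Y$ be the normalization of the closure of this point. It comes with morphisms $q_1,\dots,q_\delta:Y\to Z$, and $\rho=\pi q_a$ is independent of $a$. The map $\rho$ is finite over the open set where $\pi$ is finite. Each $q_a$ defines a homomorphism of $\OO_Y$-algebras $q_a^*:\rho^*\pi_*\OO_Z\to\OO_Y$.

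(B) Let $C\subset Z$ be an irreducible curve such that $\pi$ is finite over the generic point of $\pi(C)$. By condition (iii), $\pi$ is also flat over that point. Choose an irreducible curve $C'\subset Y$ with $q_1(C')=C$, and let $\tC$ be its normalization. The maps $q_a$ and $\rho$ induce maps $\gamma_a:\tC\to Z$ and $\varphi:\tC\to\PP^n$. Put
\[
I=\{a\mid\gamma_a=\gamma_1\},\qquad \mu=|I|,\qquad h=\deg\varphi^*\OO(1).
\]
Twists of sheaves on $\tC$ are taken with respect to $\varphi^*\OO(1)$.

(C) The generic stalk of $\varphi^*\pi_*\OO_Z$ is a $\CC(\tC)$-algebra of dimension $\delta$. An element $f$ of it has eigenvalues $\gamma_1^*f,\dots,\gamma_\delta^*f$. Hence its local factor $(A,\fm)$ belonging to $\gamma_1$ has dimension $\mu$. So $\mu$ is the length of the fibre of $\pi$ at a general point of $C$.

Let $\cA\subset A$ be the image of $\varphi^*\pi_*\OO_Z$. For $b\notin I$, let $\mathcal I_b\subseteq\cA$ be the image of the kernel of $\gamma_b^*:\varphi^*\pi_*\OO_Z\to\OO_{\tC}$. Put
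\[
\cJ=\prod_{b\notin I}\mathcal I_b\subseteq\cA .
\]
Both $\cA$ and $\cJ$ are vector bundles of rank $\mu$ on $\tC$.
\end{notation}

\begin{theorem}\label{key}
{\rm (a)} We have
\[
\mu\deg\gamma_1^*N\le-\deg\cA-\deg\cJ .
\]
{\rm (b)} Assume in addition that $Z$ is klt and that $\pi$ is finite. Let $v\in C$ be a point such that $\fm_{\pi(v)}\OO_{Z,v}$ is a reduction of $\fm_v$. Suppose that for each $t\in\gamma_1^{-1}(v)$ there are at least $\lambda$ indices $b\notin I$ with $\gamma_b(t)=v$. Then
\[
\mu\deg\gamma_1^*N\le-\deg\cA-\deg\cJ-\mu(\lambda-n)\deg(\tC\to C).
\]
\end{theorem}

\begin{proof}
For a $\mu$-tuple $u$ of local sections of $\rho^*\pi_*\OO_Z$, put
\[
D(u)=\det(q_a^*u_i)_{a\in I,\ 1\le i\le\mu}.
\]
For two such tuples $u,u'$ and a local generator $\theta$ of $\cN^{[m]}$, put
\[
\Psi(u,u',\theta)=\bigl(D(u)D(u')\bigr)^m\prod_{a\in I}q_a^*\theta\ \in\CC(Y).
\]

\emph{Step 1: The trace form.} Let $G\subset Y$ be a prime divisor such that $\rho(G)$ is a divisor. Over the generic point of $\rho(G)$, the map $\pi$ is finite and flat and $Z$ is Gorenstein. So $\cN$ has a generator $\theta_0$ there, and the form $\operatorname{Tr}(\theta_0ff')$ on $\pi_*\OO_Z$ is perfect. After base change we find that
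\begin{equation}\label{form}
\langle f,f'\rangle=\sum_{a=1}^\delta q_a^*(\theta_0)\,q_a^*(f)\,q_a^*(f')
\end{equation}
is a perfect $\OO_{Y,G}$-valued form on $(\rho^*\pi_*\OO_Z)_G$.

\emph{Step 2: The generic point of $C'$.} Let $O$ be the local ring of $Y$ at this point, and let $B$ be the stalk of $\rho^*\pi_*\OO_Z$ there. Then $B$ is free over $O$. Choose $f\in B$ with $\gamma_b^*f\ne\gamma_1^*f$ for all $b\notin I$. Its characteristic polynomial is the product of the comaximal polynomials $\prod_{a\in I}(T-q_a^*f)$ and $\prod_{b\notin I}(T-q_b^*f)$. Accordingly $B=B_1\times B_2$, where $B_1$ is free of rank $\mu$ with closed fibre $A$. The map $q_a^*$ factors through $B_1$ if $a\in I$, and through $B_2$ otherwise.

Let $\beta$ be a basis of $B_1$, and let $\theta$ generate $\cN^{[m]}$ at the generic point of $C$. We claim that $\Psi(\beta,\beta,\theta)$ is a unit of $O$. Since $O$ is normal, it suffices to check this along each prime divisor $G\supseteq C'$. Step 1 applies to $G$, because $\rho$ is finite at the generic point of $C'$. The factors $B_1$ and $B_2$ are orthogonal for \eqref{form}. Hence the Gram determinant of $\beta$, which is $D(\beta)^2\prod_{a\in I}q_a^*\theta_0$, is a unit along $G$. For $a\in I$, the functions $q_a^*\theta$ and $q_a^*\theta_0^m$ differ by a unit along $G$. This proves the claim.

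Now $D(u)/D(\beta)$ is the determinant of the image of $u$ in $B_1$ with respect to $\beta$. Therefore the restriction of $\Psi$ to $C'$ defines a non-zero rational homomorphism
\[
\psi:(\det\cA\otimes\det\cJ)^{m}\otimes\bigl(\gamma_1^*\cN^{[m]}\bigr)^{\mu}\dashrightarrow\OO_{\tC}.
\]

\emph{Step 3: $\psi$ has no poles.} Let $t\in\tC$, let $\xi\in Y$ be its image, and let $U$ be an affine neighbourhood of $\varphi(t)$. The stalk $\cA_t$ is spanned by regular functions on $\pi^{-1}(U)$. The stalk $\cJ_t$ is spanned by the images of the products
\begin{equation}\label{products}
f_0\prod_{b\notin I}(f_b-q_b^*f_b),\qquad f_0,f_b\in\Gamma(\pi^{-1}(U),\OO_Z).
\end{equation}
Choose bases $u$ of $\cA_t$ and $u'$ of $\cJ_t$ from these spanning sets. On $\rho^{-1}(U)$ consider the $\mathbb Q$-Cartier divisor
\[
\Phi=\operatorname{div}\bigl(D(u)D(u')\bigr)-\sum_{a\in I}q_a^*R .
\]
We have $q_b^*u'_j=0$ for all $b\notin I$. So for $G$ as in Step 1, meeting $\rho^{-1}(U)$,
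\[
D(u)D(u')\prod_{a\in I}q_a^*\theta_0=\det\bigl(\langle u_i,u'_j\rangle\bigr)\in\OO_{Y,G}.
\]
Thus $\Phi$ has non-negative coefficient along $G$.

Let $Y\to Y'\to\PP^n$ be the Stein factorization of $\rho$. We have just shown that the direct image of $\Phi$ on $Y'$ is effective. By \eqref{contracted}, $-\Phi$ is nef over $Y'$. The negativity lemma \cite[Lemma 3.39]{KM} says that these two properties force $\Phi$ to be effective. If $\theta$ generates $\cN^{[m]}$ at $\gamma_1(t)$, then $\Psi=\Psi(u,u',\theta)$ is a local equation of $m\Phi$ at $\xi$. So $\psi$ is regular at $t$. Taking degrees gives (a).

\emph{Step 4: Proof of {\rm (b)}.} We may assume $\lambda>n$. Keep the notation of Step 3, with $\gamma_1(t)=v$, and put $y=\pi(v)$. As $\rho$ is finite, the normalized blow-up of $\fm_y\OO_Y$ is finite over the blow-up of $\PP^n$ at $y$. So each Rees valuation $\nu$ of $\fm_y\OO_{Y,\xi}$, scaled by $\nu(\fm_y)=1$, restricts to $\operatorname{ord}_y$.

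If $q_a(\xi)=v$, then $\nu_a=\nu\circ q_a^*$ is centred at $v$, and $\nu_a(\fm_v)=1$ by the assumption on reductions. Hence $q_a^*u'_j$, for $a\in I$, has at least $\lambda$ factors in \eqref{products} of value $\ge1$. So $\nu(D(u'))\ge\mu\lambda$.

On the other hand, $K_Z-R=\pi^*K_{\PP^n}$. By the ramification formula \cite[proof of Proposition 5.20]{KM}, the log discrepancy of $\nu_a$ on $Z$ is $n-\nu_a(R)$. Since $Z$ is klt, $\nu_a(R)\le n$. Altogether $\nu(\Psi)\ge m\mu(\lambda-n)$. So $\Psi$ is integral over $\fm_y^{m\mu(\lambda-n)}\OO_{Y,\xi}$. Summing over all $t\in\gamma_1^{-1}(v)$, we see that $\psi$ has at least $m\mu(\lambda-n)\deg(\tC\to C)$ zeros.
\end{proof}

\begin{corollary}\label{basis}
Suppose that $A$ has a basis consisting of global sections $u_i$ of $\cA(j_i)$, $1\le i\le\mu$. Suppose also that some $w\in H^0(Z,L)$ satisfies $\gamma_b^*w\neq\gamma_1^*w$ for all $b\notin I$. Then
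\[
-\deg\cA-\deg\cJ\le\Bigl(\mu(\delta-\mu)+2\sum j_i\Bigr)h,
\]
and consequently
\[
N\cdot C\le\Bigl(\delta-\mu+\frac2\mu\sum j_i\Bigr)L\cdot C .
\]
\end{corollary}

\begin{proof}
The product $g=\prod_{b\notin I}(w-\gamma_b^*w)$ is a section of $\cJ(\delta-\mu)$ and a unit of $A$. So the $u_i$ and the $gu_i$ define injections $\bigoplus\OO(-j_i)\to\cA$ and $\bigoplus\OO(-j_i-\delta+\mu)\to\cJ$. Now apply Theorem \ref{key}(a).
\end{proof}

\section{Double Point Classes}

From now on we put $N=K_X+(n+1)H$. We begin with outer projections.

\begin{theorem}\label{outer}
Let $X\subset\PP^r$ be admissible.
\begin{enumerate}
\item[(a)] The class $(d-n-2)H-K_X$ is nef.
\item[(b)] If $C\subset X$ is an irreducible curve with $\dim T_xX\ge r-1$ for all $x\in C$, then $N\cdot C\le(d-e+2)H\cdot C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C\subset X$ be any irreducible curve. We apply Section 3 to a finite linear projection $\pi:X\to\PP^n$, so that $\delta=d$. The elements $w-\gamma_1^*w$, where $w$ runs through the linear forms, are sections of $\cA(1)$ and generate $\fm$. Products of them give a basis of $A$ as in Corollary \ref{basis}, in which the degree $j$ occurs $\dim\fm^j/\fm^{j+1}$ times.

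Put $\varepsilon=\dim\fm/\fm^2$. If $\varepsilon=0$, then $\mu=1$ and $\sum j_i=0$. If $\varepsilon\ge1$, then the degree $0$ occurs once, the degree $1$ occurs $\varepsilon$ times, and the remaining degrees are at most $2,3,\dots,\mu-\varepsilon$. Hence
\begin{equation}\label{degrees}
2\sum j_i\le\mu(\mu-1)-(\varepsilon-1)(2\mu-\varepsilon-2),\qquad \mu\ge\varepsilon+1 .
\end{equation}
A general linear form $w$ is as required in Corollary \ref{basis}. So in both cases
\begin{equation}\label{outerbound}
-\deg\cA-\deg\cJ\le\mu(d-1)h .
\end{equation}
Thus $N\cdot C\le(d-1)H\cdot C$, which is (a).

For (b) we may assume $e\ge2$. The fibres of $\pi$ are cut out by $n$ equations, so $\varepsilon\ge e-1$. Moreover
\[
\frac{(\varepsilon-1)(2\mu-\varepsilon-2)}{\mu}\ge\frac{(\varepsilon-1)\varepsilon}{\varepsilon+1}\ge\varepsilon-2\ge e-3 .
\]
Now use \eqref{degrees} and Corollary \ref{basis}.
\end{proof}

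\begin{corollary}\label{slc}
Let $X\subset\PP^r$ be semi-log canonical and Cohen--Macaulay outside a finite set. Then $H^i(X,\OO_X(k))=0$ for all $i>0$ and $k\ge d-n-1$.
\end{corollary}

\begin{proof}
By Theorem \ref{outer}(a), $kH-K_X$ is ample. On a projective semi-log canonical variety this implies the vanishing of the higher cohomology of $\OO_X(k)$, by \cite{Fj}.
\end{proof}

We now turn to inner projections.

\begin{theorem}\label{inner}
Let $X\subset\PP^r$ be admissible with $e\ge2$. Assume that some positive Cartier multiple of $K_X+(n-1)H$ has a non-zero section. Then
\[
N\cdot C\le(d-e)H\cdot C,\quad\text{that is,}\quad\bigl((d-r-1)H-K_X\bigr)\cdot C\ge0,
\]
for every irreducible curve $C\subset X$ which contains infinitely many birational centres.
\end{theorem}

The proof needs an elementary lemma.

\begin{lemma}\label{monomials}
Let $A_0$ be a local $\CC$-algebra of length $\mu$ whose maximal ideal is generated by $w_1,\dots,w_e$. Assume that $w_e^s\ne0$ and that $w_i^{s+1}=0$ for all $i$. Give $w_e$ weight $1$ and all other $w_i$ weight $2$. Then $A_0$ has a basis of monomials whose weights add up to at most $\binom\mu2$.
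\end{lemma}

\begin{proof}
Take the standard monomials for the lexicographic order in which $w_e$ is smallest. This basis is closed under taking divisors. It contains $1,w_e,\dots,w_e^s$ and no $w_i^{s+1}$. List these powers of $w_e$ first, and then the other monomials by increasing degree. It suffices to show that the weight of each monomial is at most the number of its predecessors.

This is clear for the powers of $w_e$. Consider $w_e^\alpha v$, where $v$ is a monomial of degree $\beta\ge1$ in the other variables. Then $s\ge\max(\alpha,1)$. Let $\tau\ge\beta+1$ be the number of divisors of $v$. Counting the powers of $w_e$ and the proper divisors of $w_e^\alpha v$, we find at least $s+(\alpha+1)(\tau-1)$ predecessors. If $\alpha\ge1$, this is at least $\alpha+2\beta$. If $\alpha=0$ and $v$ is a power of one variable, then $s\ge\beta$. If $\alpha=0$ and $v$ involves at least two variables, then $\tau\ge2\beta$. In both of these cases there are at least $2\beta$ predecessors.
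\end{proof}

\begin{proof}[Proof of Theorem \ref{inner}]
Consider the pairs $(x,M)$, where $x\in C$ and $M$ is an $e$-plane through $x$. They form an irreducible variety, and the length of $\OO_{X\cap M,x}$ attains its minimum on a dense open subset of it. Choose $(x,M)$ in this subset so that $x$ is a birational centre and a Cohen--Macaulay point, and $M$ is general through $x$. Put $A_0=\OO_{X\cap M,x}$.

Let $\sigma$ be the section given by the hypothesis. Put $\Gamma=(X\cap M)\setminus\{x\}$. By Bertini's theorem, $\Gamma$ consists of smooth points of $X$ at which $M$ is transversal, and it avoids $C$ and the zeros of $\sigma$. The projection from $x$ maps $\Gamma$ bijectively onto a general zero-dimensional linear section of the image of $X$. By the general position theorem, this section consists of at least $e$ points of $\PP^{e-1}$ in linearly general position.

Choose $p_1,\dots,p_e\in\Gamma$. Choose linear forms $w_i$ which vanish at $x$ and at the $p_j$ with $j\ne i$, but not at $p_i$. They generate the maximal ideal of $A_0$. After renumbering the points, they satisfy the hypothesis of Lemma \ref{monomials}.

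Let $\Lambda$ be a hyperplane of $M$ which contains $p_1,\dots,p_{e-1}$ and no other point of $X\cap M$. Let $Z$ be the blow-up of $X$ at these $e-1$ points, with exceptional divisors $E_i$. The projection from $\Lambda$ is a morphism $\pi:Z\to\PP^n$, and
\[
L=H-\sum E_i,\qquad \delta=d-e+1,\qquad K_Z=K_X+(n-1)\sum E_i .
\]
By transversality, $\pi$ maps $E_i$ isomorphically onto a hyperplane $\{\ell_i=0\}$ which does not contain $\pi(x)$. So the fibre of $\pi$ through $x$ is $(X\cap M)\setminus\{p_1,\dots,p_{e-1}\}$. In particular, $\pi$ is finite and flat over a neighbourhood of $\pi(x)$.

We check \eqref{contracted}. A contracted curve $V$ lies in no $E_i$, and $\sum E_i\cdot V=H\cdot V>0$. So its image in $X$ passes through some $p_i$, and $\sigma$ does not vanish identically on it. Hence
\[
K_Z\cdot V=(K_X+(n-1)H)\cdot V\ge0 .
\]

Regard $C$ as a curve in $Z$ and apply Section 3. By semicontinuity and the minimality of our choice, $\mu$ is the length of $A_0$. Thus any functions which form a basis of $A_0$ also form a basis of $A$. Now $w_e$ is a section of $L$. For $i<e$, the product $\ell_iw_i$ is a section of $L^2$, because $\pi^*\ell_i$ vanishes on $E_i$. Also $\ell_i$ is a unit at $x$. So Lemma \ref{monomials} gives a basis as in Corollary \ref{basis} with $2\sum j_i\le\mu(\mu-1)$.

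By general position, $x$ is the only point of its fibre at which the section $w_e$ of $L$ vanishes. So we may take $w=w_e$ in Corollary \ref{basis}. Since $C$ misses the $E_i$, we obtain $N\cdot C\le(\delta-1)H\cdot C=(d-e)H\cdot C$.
\end{proof}

\begin{remark}
Both theorems are sharp. The class in Theorem \ref{outer}(a) is zero for hypersurfaces. The class in Theorem \ref{inner} is zero for all linearly normal Del Pezzo varieties, including the non-normal ones listed in \cite[Section 6]{BP}. Neither of the two extra hypotheses of Theorem \ref{inner} can be dropped. This is shown by scrolls and by Roth varieties, respectively; see \cite{Il,No}.
\end{remark}

\section{The Regularity Bound in the Log Terminal Case}

\begin{theorem}\label{main}
Let $X\subset\PP^r$ be a non-degenerate projective variety of degree $d$ and codimension $e$ with klt singularities. Then $\reg(\OO_X)\le d-e$.
\end{theorem}

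We first treat the situations to which Theorem \ref{inner} does not apply.

\begin{lemma}\label{noadjoint}
If $X$ is klt and $H^0(X,\omega_X(n-1))=0$, then either $X$ is smooth or $H^1(X,\OO_X(k))=0$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $X=X_n\supset\dots\supset X_1$ be general linear sections, and let $g$ be the genus of $X_1$. For $j\ge3$ we have $H^1(\omega_{X_j}(j-2))=0$, by Notation and Remarks \ref{klt}(B) and duality. By adjunction it follows that $H^0(\omega_{X_2}(1))=0$. So $H^2(\OO_{X_2}(-1))=H^2(\OO_{X_2})=0$. Using \ref{klt}(B) again, we get $h^1(\OO_X)=g$ and $h^2(\OO_X)=0$.

Suppose that $g=0$. By induction on $j$, the maps $H^1(\OO_{X_j}(k-1))\to H^1(\OO_{X_j}(k))$ are surjective for $k\ge0$. Since $H^1(\OO_{X_j}(-1))=0$ for $j\ge2$, all these groups vanish.

Suppose that $g>0$. As $X$ has rational singularities, the Albanese map of a resolution factors through $X$. As $h^2(\OO_X)=0$, it is a fibration $X\to B$ with connected fibres over a smooth curve of genus $g$. The map $X_1\to B$ is \'etale by Hurwitz's formula. It is surjective on fundamental groups by the Lefschetz theorem. So it is an isomorphism. Thus all fibres of $X\to B$ are Cohen--Macaulay schemes of degree one, that is, linear spaces. Therefore $X$ is smooth.
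\end{proof}

The next lemma is a variant of an argument of B.~Segre; compare \cite{CC,No}.

\begin{lemma}\label{segre}
Assume that $e\ge2$ and that $X$ is not a cone. Let $C\subset X$ be an irreducible curve which contains only finitely many birational centres. Let $X_0$ be the image of $X$ under the projection from $\Pi=\langle C\rangle$. For general $y\in X_0$, let $F_y\subset X$ be the closure of the fibre over $y$.
\begin{enumerate}
\item[(a)] $F_y$ is a hypersurface in $\langle\Pi,y\rangle$, and $X_0$ has codimension $e-1$.
\item[(b)] Let $\Theta\subseteq\PP^r$ be a linear space. Suppose that for general $y$ there is a point $v\in F_y\cap\Pi$ with $T_vX\subseteq\Theta$. Then $\dim\Theta\ge r-1$.
\item[(c)] If $\Pi\not\subseteq X$, then $\dim T_xX\ge r-1$ for all $x\in X\cap\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): For general $x\in C$ and $p\in X$, the line $\langle x,p\rangle$ contains a third point $z\in X$. By generic smoothness of the projection from $x$, we have $T_zX\subset\langle x,T_pX\rangle$. Fix $p$ and let $x$ move on $C$. In homogeneous coordinates $z=\alpha x+\beta p$ with $\alpha\ne0$, and differentiation gives $T_xC\subset\langle x,T_pX\rangle$. Since $X$ is not a cone, $x\notin T_pX$. So the projection from $T_pX$ maps $C$ to a point, and $T_pX\cap\Pi$ is a hyperplane in $\Pi$. This gives (a).

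(b): The cone $J$ over $X_0$ with vertex $\Pi$ has dimension $n+1$. Its tangent space along $\langle\Pi,y\rangle$ is $\langle\Pi,T_yX_0\rangle$. This space contains $T_pX$ as a hyperplane, for a general point $p$ of any component of $F_y$. Letting $p$ tend to $v$, we see that $T_vX$ contains a hyperplane of $\langle\Pi,T_yX_0\rangle$. Hence either $J\subseteq\Theta$ or the projection from $\Theta$ maps $J$ to a point. As $J$ is non-degenerate, (b) follows.

(c): Let $X_0'\to X_0$ be a resolution, and let $P\to X_0'$ be the projective bundle whose fibres are the spaces $\langle\Pi,y\rangle$. The preimage of $\Pi$ in $P$ is $\Pi\times X_0'$. The strict transform of $X$ is a divisor in $P$. It cuts a divisor on $\Pi\times X_0'$ whose image in $\Pi$ is $X\cap\Pi\ne\Pi$. The support of this divisor must therefore be $(X\cap\Pi)\times X_0'$. So $X\cap\Pi\subseteq F_y$ for general $y$, and (b) applies with $\Theta=T_xX$.
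\end{proof}

\begin{lemma}\label{line}
In the situation of Lemma \ref{segre}, assume that $X$ is klt, that $n\ge3$ and that $C=\Pi$ is a line. Then either $N\cdot C\le d-e+n-1$ or $H^1(X,\OO_X(k))=0$ for all $k\ge0$.
\end{lemma}

\begin{proof}
We apply Section 3 to the projection $\pi:X\to\PP^n$ from a general $(e-1)$-plane $\Lambda$. Here $h=\deg(\tC\to C)$. As sets,
\[
\pi^{-1}(\pi(C))=X\cap\langle\Lambda,C\rangle=C\cup F_1\cup\dots\cup F_{d_0},\qquad d_0=\deg X_0 .
\]
Each $F_i$ is a curve in a plane $\langle C,y_i\rangle$ with $y_i\in\Lambda$. The $y_i$ form a general linear section of $X_0$, so we may assume that $y_1,\dots,y_e$ span $\Lambda$.

The curve $F_i\times_{\pi(C)}\tC$ is flat over $\tC$, so it is a union of graphs of maps $\gamma_b$. This gives the following fact.
\begin{equation}\label{collision}
\begin{gathered}
\text{If $v\in F_i\cap C$ and $\gamma_1(t)=v$, then some $b\notin I$}\\
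\text{satisfies $\gamma_b(\tC)\subseteq F_i$ and $\gamma_b(t)=v$.}
\end{gathered}
\end{equation}

\emph{Case 1: Some point $v\in C$ lies on $F_y$ for all general $y$.} Since $\Lambda$ is general, $\fm_{\pi(v)}$ generates a reduction of $\fm_v$. By \eqref{collision}, Theorem \ref{key}(b) applies with $\lambda=e$. Together with \eqref{outerbound}, it gives $N\cdot C\le d-1-(e-n)$.

In the remaining cases there is no such point. Then, for general $y$, the points of $F_y\cap C$ avoid any given finite subset of $C$. Let $\Sigma$ be the closure of the union of the spaces $T_xX$ for general $x\in C$.

\emph{Case 2: $X$ is smooth at a general point of $C$.} For general $y$, a point $v\in F_y\cap C$ is a smooth point of $X$. So every limit of planes $\langle C,p\rangle$, with $p\in X\setminus C$ tending to $v$, lies in $T_vX$. In particular $F_y\subset\langle C,y\rangle\subseteq T_vX$, and therefore $X\subseteq\Sigma$.

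Now $\Sigma$ is the image of a $\PP^n$-bundle $P=\PP(\mathcal E)$ over $C\cong\PP^1$, with $\mathcal E$ globally generated. As $X$ is not a linear space, its preimage in $P$ is a proper subset. So some prime divisor $X'\subset P$ maps onto $X$. We have $H^1(\OO_P(k))=0$ for $k\ge0$. Since $n\ge3$, every line bundle on $P$ has vanishing $H^2$. Hence $H^1(\OO_{X'}(k))=0$ for $k\ge0$, and Notation and Remarks \ref{klt}(C) gives $H^1(\OO_X(k))=0$.

\emph{Case 3: $X$ is singular along $C$.} Then $\varepsilon=\dim\fm/\fm^2\ge1$. Let $w_1,\dots,w_e$ be linear forms vanishing on $C$, with $w_k(y_i)\neq0$ exactly when $i=k$, for $i\le e$. Let $W$ be their span. They generate $\fm$. Choose monomials $u_1=1,u_2,\dots,u_\mu$ in the $w_k$, of degrees $j_i$, whose initial forms are a basis of $\gr_\fm A$. Give $\cA$ and $\cJ$ the filtrations induced by the powers of $\fm$. We estimate both degrees on the graded pieces.

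We begin with $\cJ$. Take a general $w\in W$, and put $f_b=\gamma_b^*w$ and $f=\prod_{b\notin I}f_b$. Then $f\ne0$. Let $u$ be one of our monomials, of degree $j$. The element $u\prod_{b\notin I}(w-f_b)$ shows that $fu$ is a global section of $(\gr^j\cJ)(d-\mu+j)$.

Suppose that $w_k$ divides $u$, and let $i\le e$ with $i\ne k$. Choose $v_i\in F_i\cap C$. For $t\in\gamma_1^{-1}(v_i)$, take $b$ as in \eqref{collision}. Since $w_k$ vanishes on $F_i$, it is a section of $\mathcal I_b(1)$. So we can omit the factor $w-f_b$ above, and $(f/f_b)u$ still lies in $\gr^j\cJ$ near $t$. Thus $fu$ vanishes at $t$ to order at least $\operatorname{ord}_tf_b$. As $\Lambda$ is general, the line $\langle v_i,y_i\rangle$ is not tangent to any branch of $F_i$ at $v_i$. Hence $\operatorname{ord}_tf_b$ is at least the ramification index of $\tC\to C$ at $t$.

Any two of the $y_i$ form a general pair of points of $X_0$, so the $v_i$ are distinct. Therefore $fu$ has at least $(e-1)h$ zeros whenever $u\ne1$, and
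\begin{equation}\label{degJ}
-\deg\cJ\le\Bigl(\mu(d-\mu)+\sum j_i-(\mu-1)(e-1)\Bigr)h .
\end{equation}

Next we consider $\cA$. By Lemma \ref{segre}(b), the span of $\Sigma$ has codimension at most one. The irreducible variety $\Sigma$ either is a linear space or has dimension $n+\varepsilon+1$. In both cases $\Sigma\cap\Lambda$ is irreducible and spans $\langle\Sigma\rangle\cap\Lambda$. So the forms in $W$ which vanish on $T_xX\cap\Lambda$ for general $x\in C$ make up a space of dimension at most one. This space is the kernel of $W\to\fm/\fm^2$.

It follows that the image of $W\otimes\OO_{\tC}$ in $(\gr^1\cA)(1)$ is the pull-back of a globally generated bundle of rank $\varepsilon$ on $C\cong\PP^1$ with at least $e-1$ independent sections. Such a bundle has degree at least $e-1-\varepsilon$. Using the monomials $u_i$ on the other graded pieces, we get
\begin{equation}\label{degA}
-\deg\cA\le\Bigl(\sum j_i-(e-1-\varepsilon)\Bigr)h .
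\end{equation}
By \eqref{degrees}, $2\sum j_i\le\mu(\mu-1)-(\varepsilon-1)$. So Theorem \ref{key}(a), \eqref{degJ} and \eqref{degA} give $\mu\,N\cdot C\le\mu(d-e)+1$. This is stronger than the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The theorem is clear if $e\le1$. For $n\le2$ it follows from \cite{GLP}; see \cite[Lemma 2.1]{KP}. So let $e\ge2$ and $n\ge3$.

By induction, \eqref{EG} holds for a general hyperplane section. Hence the map $H^i(\OO_X(k))\to H^i(\OO_X(k+1))$ is injective for $i\ge2$ and $k\ge d-e-i$. By Serre vanishing, this gives \eqref{EG} for $i\ge2$. It remains to show that
\begin{equation}\label{H1}
H^1(X,\OO_X(k))=0\quad\text{for }k\ge d-e-1 .
\end{equation}
Assume that \eqref{H1} fails. By \cite{KP} the theorem holds for smooth varieties, so Lemma \ref{noadjoint} shows that $H^0(\omega_X(n-1))\ne0$. Thus Theorem \ref{inner} is available. We claim that every irreducible curve $C\subset X$ satisfies
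\begin{equation}\label{goal}
N\cdot C\le(d-e+n-1)H\cdot C .
\end{equation}

By Theorem \ref{inner}, this holds if $C$ contains infinitely many birational centres. In particular it holds for curves through a general point of $X$. If $X$ is a cone, every curve degenerates to a union of lines through a vertex, and these lines form a connected family. Then all curves are numerically proportional, and \eqref{goal} follows. So we may assume that we are in the situation of Lemma \ref{segre}. There are three cases.

If $\Pi\not\subseteq X$, then \eqref{goal} follows from Lemma \ref{segre}(c) and Theorem \ref{outer}(b), because $n\ge3$.

Suppose that $\Pi\subseteq X$ and $\dim\Pi\ge2$. Let $F$ be a component of a general $F_y$. The class $F\cdot H^{\dim\Pi-1}$ is represented by an irreducible curve through a general point of $X$. Since $F\cap\Pi$ is a hyperplane section of $F$, the same class is represented by a curve in $\Pi$. All curves in $\Pi$ are numerically proportional, so \eqref{goal} holds.

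Finally, if $\Pi$ is a line, then \eqref{goal} follows from Lemma \ref{line} and the failure of \eqref{H1}.

By \eqref{goal}, the class $(d-e-2)H-K_X$ is nef. So $kH-K_X$ is ample for $k\ge d-e-1$, and Notation and Remarks \ref{klt}(B) gives \eqref{H1}. This contradiction completes the proof.
\end{proof}

\begin{corollary}\label{projnormal}
A non-degenerate klt variety $X\subset\PP^r$ satisfies $\reg(X)\le d-e+1$ if and only if it is $(d-e)$-normal. In particular, the Eisenbud--Goto conjecture holds for all projectively normal klt varieties. \qed
\end{corollary}

\section{Projections of Rational Normal Scrolls}

The Eisenbud--Goto bound holds for projections of rational normal scrolls from a point \cite{BS}. We now show that it fails badly for larger centres. As in \cite{MP}, the method is to encode an ideal of large regularity in a prime ideal, but the encoding is different.

\begin{theorem}\label{scroll}
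Let $\mathfrak a\subset\CC[z_0,\dots,z_s]$ be a non-zero ideal generated by quadrics. For every $e>2(s+1)^3$ there is a non-degenerate variety $X$ of codimension $e$ such that
\begin{enumerate}
\item[(a)] $X$ is a finite birational projection of a smooth rational normal scroll;
\item[(b)] $d-e\le(s+1)^3+2$;
\item[(c)] $\reg(\OO_X)\ge\reg(\mathfrak a)-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The module $Q=\bigl((z_0,\dots,z_s)/\mathfrak a\bigr)(1)$ has $s+1$ generators of degree $0$. It is presented by a matrix $(\lambda_{ij}(z))$ of linear forms, with rows indexed by $0\le i\le s$. Put $B=\CC[x,y]$. Let $G$ be the $B$-module with generators $z_0,\dots,z_s$ and relations
\[
(x,y)^{s+1}z_i=0,\qquad\sum_i x^iy^{s-i}\lambda_{ij}(z)=0 .
\]
Then $\ell=\dim_\CC G\le(s+1)^3$. The part of $\Sym_BG$ of degree $s$ in $x,y$ is isomorphic to $Q$.

Put $k=e-2\ell$. Take as coordinates $a_0,a_1,a_2$ and $b_0,\dots,b_k$, together with three copies of the vector space $G$, whose elements we write as $g,g',g''$. We denote the module structure of $G$ by a dot. Let $X$ be the closure of the union of the linear spaces
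\[
a_2=ta_1-t^2a_0,\quad g'=t^2g-t(x\cdot g),\quad g''=tg'+t(y\cdot g),\quad b_i=tb_{i-1}
\]
for $t\in\CC$. Here $g$ runs through $G$ and $1\le i\le k$.

For a basis of $G$, these equations are independent for every $t$, and so are their leading coefficients in $t$. So they define a subbundle $\OO(-2)^{\ell+1}\oplus\OO(-1)^{\ell+k}$ of the trivial bundle of linear forms on $\PP^1$. It has no sections, so $X$ is non-degenerate. The quotient $\mathcal E$ has rank $\ell+3$ and degree $3\ell+k+2$. It is ample, because the linear spaces have no common point. The map $\PP(\mathcal E)\to X$ is birational, as $t=b_1/b_0$. Hence $X$ has codimension $2\ell+k=e$ and degree $e+\ell+2$. This proves (a) and (b).

The coordinate ring of $X$ is trigraded by the degrees in the variables $a$, $g$ and $b$. Take its part of $b$-degree zero, put $a_0=1$, and call the resulting ring $S$. Identify $B$ with $\CC[a_1,a_2]$ by $x=a_1$ and $y=a_2$, and let $B[G]=B\otimes\Sym_\CC G$. Since $t^2=a_1t-a_2$, we have
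\[
B[G]\subseteq S\subseteq B[G]\oplus B[G]\,t .
\]
Moreover
\[
g'=t(a_1g-x\cdot g)-a_2g,\qquad g''=t^2(a_1g-x\cdot g)-t(a_2g-y\cdot g).
\]
Therefore $S=B[G]\oplus Jt$, where the ideal $J$ is generated by the elements $a_1g-x\cdot g$ and $a_2g-y\cdot g$. Thus $B[G]/J=\Sym_BG$.

Suppose that $\OO_X$ is $c$-regular; then $c\ge1$. The module $\bigoplus_{j\ge c}H^0(\OO_X(j))$ has a linear resolution. It embeds in $\bigoplus_jH^0(\Sym^j\mathcal E)$, so all three of its degrees are non-negative. Hence its $i$-th syzygies have $g$-degree at most $c+i$. After $a_0$ is inverted, this module agrees with the coordinate ring. It follows that $S$, graded by the $g$-degree over the base ring $B$, is $c$-regular.

This regularity is measured by local cohomology with support in the ideal of elements of positive degree. So it can be computed over $B[G]$, over which $S$ is finite. The direct summand $J$ is then $c$-regular, and $\Sym_BG$ is $(c-1)$-regular. The local cohomology of $\Sym_BG$ can be computed with respect to $z_0,\dots,z_s$. Its direct summand $Q$ is therefore a $(c-1)$-regular $\CC[z]$-module. Hence $\reg(\mathfrak a)\le c+1$, which proves (c).
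\end{proof}

\begin{remark}
For each $p\ge1$, Koh \cite{Ko} constructed an ideal in $22p-1$ variables, generated by quadrics and one linear form, which has a minimal first syzygy of degree at least $2^{2^{p-1}}$. We eliminate the linear form and apply Theorem \ref{scroll}. In every sufficiently large codimension we obtain projections of smooth rational normal scrolls with
\[
d-e\le(22p)^3\qquad\text{and}\qquad\reg(\OO_X)\ge2^{2^{p-1}}-2 .
\]
So the hypothesis of Theorem \ref{main} cannot be replaced by smoothness of the normalization, even when $d/e$ is arbitrarily close to $1$.
\end{remark}

\end{document}
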